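\documentclass[12pt]{article}

\usepackage{amssymb,amsthm,amsmath}

\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\MI}{\mathrm{MI}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\title{Tail and moment estimates for chaoses generated by random vectors with dependent coordinates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove two-sided deterministic estimates for moments of decoupled chaoses of every order generated by isotropic random vectors whose coordinates need not be independent. It is enough that the vectors, possibly after Gaussian smoothing, satisfy a logarithmic Sobolev inequality or just Talagrand's two-level transport inequality. The distribution enters the estimates only through moments of linear forms. The upper bound is valid for all polynomials in a single vector and yields a decoupling inequality for dependent variables. It follows from a structure theorem: every set of probability $e^{-p}$ carries a measure whose cumulant tensors of orders $2,\ldots,d$ differ from those of the given law by $O(\sqrt p)$ in the Hilbert--Schmidt norm and by $O(1)$ in the operator norm.\\

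2020 AMS Classification: Primary 60E15, Secondary 60G15, 94A17
\end{abstract}

\section{Introduction}

By a decoupled chaos of order $d$ we mean the value of a multilinear form on independent centered random vectors $X^1,\ldots,X^d$ in $\R^n$,
\begin{equation}\label{chaos}
S=\sum_{i_1,\ldots,i_d=1}^n a_{i_1,\ldots,i_d}X^1_{i_1}\cdots X^d_{i_d}.
\end{equation}
It is the model case of a random variable $f(X)$, where $f$ is a polynomial and $X$ is a random vector. One would like to read off the size of $\|S\|_p=(\E|S|^p)^{1/p}$ from the coefficients, up to factors which depend neither on $n$ nor on $p$.

When all the coordinates $X^j_i$ are independent and symmetric, this problem has a long history. For variables with log-concave tails it was solved by Gluskin and Kwapie\'n \cite{GK} for $d=1$, by Lata{\l}a \cite{L1} for $d=2$, and by Adamczak and Lata{\l}a \cite{AL} for $d=3$. All orders were treated in the Gaussian case in \cite{L2}, in the exponential case in \cite{AL}, and for log-convex tails in \cite{KL}. Recently Meller \cite{M} extended the formula of \cite{AL} to every $d$ and to variables with regularly growing moments. For Gaussian chaoses with values in Banach spaces see \cite{ALM,Zhao}.

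Independence is absent in many natural examples, such as spin systems, Haar distributed matrices and uniform measures on convex bodies. Under a logarithmic Sobolev inequality, Adamczak and Wolff \cite{AW} bounded the moments of any polynomial by those of Gaussian chaoses, and related results for weakly dependent spins can be found in \cite{AKPS,GSS}. Such bounds cannot be reversed in general. For the uniform measure on $[-1,1]^n$ and $f(x)=x_1\cdots x_d$ they give $p^{d/2}$, although $|f|\le1$.

We show that the two-sided theory does not require independent coordinates. Theorems \ref{lower} and \ref{upper} give a single formula, for all $d$, which covers isotropic vectors satisfying a logarithmic Sobolev inequality, a large class of discrete measures, and vectors with independent subexponential coordinates. No symmetry is assumed. As in \cite{L2,AL}, the formula is a sum over partitions of $\{1,\ldots,d\}$. Singletons are tested against the $L_p$-centroid body of the corresponding vector. Larger blocks are tested against a set of tensors which depends neither on the distribution nor on the choice of an orthonormal basis.

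For independent coordinates, the decoupling theorem of de la Pe\~na and Montgomery-Smith \cite{dlPMS} reduces tetrahedral polynomials to \eqref{chaos}. That reduction is not available here. We prove the upper bound directly for arbitrary polynomials, and obtain a decoupling inequality as a consequence (Corollary \ref{decoupling}).

The proof of the upper bound uses no chaining. Inside any set of probability $e^{-p}$ we find a measure whose first $d$ cumulants are close to those of the ambient law (Theorem \ref{structure}), and we apply this to the set $\{f>t\}$. The measure is one piece of a decomposition of small information. Decompositions into well concentrated pieces were introduced in other settings by Austin \cite{Au} and Eldan \cite{E}. Ours comes from the convex envelope description of strong data processing inequalities due to Anantharam, Gohari, Kamath and Nair \cite{AGKN}. The main new step is Proposition \ref{stability}, a dimension-free Lipschitz estimate for cumulants with respect to a transport cost. For a recent use of mutual information in the comparison of weak and strong moments see \cite{Zhang}.

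Sections \ref{notation} and \ref{results} contain the definitions and the statements. The lower bound is proved in Section \ref{lowerproof}. Section \ref{prelim} collects elementary facts, Section \ref{decompsection} gives the decomposition, and Section \ref{stabsection} the estimate for cumulants. The remaining theorems are deduced in Sections \ref{structproof} and \ref{upperproof}. The examples are verified in the appendix.

\section{Definitions and notation}\label{notation}

Throughout, $G$ is a standard Gaussian vector and $\cE$ is a vector with independent coordinates of density $e^{-|t|}/2$. Both are independent of the other variables under consideration. We write $\cL(X)$ for the law of $X$ and $H(\nu|\mu)$ for relative entropy. Put
\[
c(x)=\sum_i\Big(\sqrt{1+x_i^2}-1\Big),\qquad
\cT(\nu,\mu)=\inf\{\E c(Y-X)\colon Y\sim\nu,\ X\sim\mu\}.
\]
The function $c$ is convex and even, $c(x)\le|x|^2/2$, and $c(\lambda x)\le\lambda^2c(x)$ for $\lambda\ge1$. Moreover
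\begin{equation}\label{cost}
\sum_i\min(|x_i|,x_i^2)\le 3c(x),\qquad c(x+y)\le 2c(x)+2c(y).
\end{equation}
A probability measure $\mu$ satisfies \emph{Talagrand's inequality} $\mathrm T(\alpha)$ if
\[
\cT(\nu,\mu)\le\alpha H(\nu|\mu)\quad\text{for all probability measures }\nu.
\]
Up to constants, this is the inequality proved in \cite{T} for the law of $\cE$. It is inherited by products, with the same constant (see \cite{GL}).

Let $\alpha\ge1$. We call a random vector $X$ in $\R^n$
\begin{itemize}
\item \emph{$\alpha$-concentrated} if $\cL(X+N)$ satisfies $\mathrm T(\alpha)$ for some random vector $N$ independent of $X$;
\item \emph{$\alpha$-nondegenerate} if $\Cov(X)\le\alpha\Id$ and $\E\Cov(X\,|\,X+\alpha G)\ge\alpha^{-1}\Id$.
\end{itemize}
The second condition implies $\Cov(X)\ge\alpha^{-1}\Id$. Both conditions become weaker as $\alpha$ grows.

For a tensor $u=(u_{i_1,\ldots,i_k})$ let $|u|$ be its Hilbert--Schmidt norm. Splitting the $k$ indices into two nonempty groups turns $u$ into a matrix, called a flattening of $u$. We denote by $\|u\|_\op$ the largest operator norm of a flattening and set
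\[
B_k(p)=\{u\in(\R^n)^{\otimes k}\colon |u|\le\sqrt p,\ \|u\|_\op\le1\},\qquad k\ge2.
\]
This set is symmetric. It is preserved when a linear contraction is applied to any of the indices. The \emph{$L_p$-centroid body} of $X$ is
\[
Z_p(X)=\{z\in\R^n\colon\langle t,z\rangle\le\|\langle t,X-\E X\rangle\|_p\ \text{ for all }t\in\R^n\}.
\]

Let $P_d$ be the set of partitions of $\{1,\ldots,d\}$. Given vectors $X^1,\ldots,X^d$, a tensor $a$ of order $d$ and $\cJ\in P_d$, we define
\[
\|a\|_{\cJ,p}=\sup\Big\langle a,\bigotimes_{I\in\cJ}u_I\Big\rangle,\qquad
\tn{a}_p=\sum_{\cJ\in P_d}\|a\|_{\cJ,p}.
\]
Here $u_I$ carries the indices $(i_j)_{j\in I}$, and the supremum runs over
\[
u_{\{j\}}\in Z_p(X^j)+B_2^n,\qquad u_I\in B_{\#I}(p)\quad\text{for }\#I\ge2,
\]
where $B_2^n$ is the Euclidean unit ball. When only one vector $X$ is given, we take $X^j=X$ for all $j$.

\paragraph{Remark} For nondegenerate vectors the summand $B_2^n$ only affects constants. In this case a matrix $a$ with singular values $s_1\ge s_2\ge\cdots$ has $\tn a_p$ comparable to
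\[
\sup_{x\in Z_p(X^1),\,y\in Z_p(X^2)}\sum_{ij}a_{ij}x_iy_j+\sum_{i\le p}s_i+\sqrt p\Big(\sum_{i>p}s_i^2\Big)^{1/2}.
\]

The letter $L$ stands for constants which depend only on $d$ and $\alpha$ and may change from line to line. Dependence on other parameters is indicated by subscripts. No constant depends on $n$ or $p$.

\section{Main results}\label{results}

\begin{thm}\label{lower}
Let $p\ge2$ and let $X^1,\ldots,X^d$ be independent, centered, $\alpha$-nondegenerate vectors with finite $p$-th moments. Then the chaos \eqref{chaos} satisfies
\[
\|S\|_p\ge\frac1L\tn a_p.
\]
\end{thm}

\begin{thm}\label{upper}
Let $p\ge2$. If $X$ is $\alpha$-concentrated, then for every polynomial $f$ of degree at most $d$,
\begin{equation}\label{upperpoly}
\|f(X)-\E f(X)\|_p\le L\sum_{k=1}^d\tn{\E\nabla^kf(X)}_{24dp}.
\end{equation}
In particular, if $X^1,\ldots,X^d$ are independent, centered and $\alpha$-concentrated, then
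\begin{equation}\label{upperchaos}
\|S\|_p\le L\tn a_{24dp}.
\end{equation}
\end{thm}

The next proposition describes the scope of these theorems.

\begin{prop}\label{examples}
Let $\beta\ge1$ and suppose that one of the following holds.
\begin{itemize}
\item[{\rm(a)}] The coordinates of $X$ are independent and $\E e^{|X_i-\E X_i|/\beta}\le2$ for all $i$.
\item[{\rm(b)}] For some $\sigma\in[0,\beta]$ the law of $X+\sigma G$ satisfies $\mathrm T(\beta)$, or it satisfies the logarithmic Sobolev inequality $\Ent(g^2)\le\beta\E|\nabla g|^2$.
\item[{\rm(c)}] $|X|$ is constant, for instance $X\in\{-1,1\}^n$, and every probability measure with density proportional to $e^{\langle t,x\rangle}$ with respect to $\cL(X)$ has covariance at most $\beta\Id$.
\end{itemize}
Then $X$ is $\alpha$-concentrated, with $\alpha$ depending only on $\beta$. If in addition $\Cov(X)\ge\beta^{-1}\Id$, then $X$ is also $\alpha$-nondegenerate.
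\end{prop}

Case (b) includes all Lipschitz images of Gaussian vectors, strongly log-concave measures, the sphere of radius $\sqrt n$, and $\sqrt m$ times a Haar distributed element of $SO(m)$.

The levels $p$ and $24dp$ are interchangeable when moments of linear forms grow regularly, that is, when for some $\beta$
\begin{equation}\label{doubling}
\|\langle t,X-\E X\rangle\|_{2p}\le\beta\|\langle t,X-\E X\rangle\|_p\qquad\text{for all }t\in\R^n,\ p\ge2.
\end{equation}
This holds with an absolute constant for log-concave vectors, and for vectors with independent symmetric coordinates having log-concave tails.

\begin{cor}\label{tails}
Let $X^1,\ldots,X^d$ be independent, centered, $\alpha$-concentrated and $\alpha$-nondegenerate vectors satisfying \eqref{doubling}. Then for $p\ge2$,
\[
L_\beta^{-1}\tn a_p\le\|S\|_p\le L_\beta\tn a_p,
\]
and
\[
\p(|S|>L_\beta\tn a_p)\le e^{-p},\qquad \p(|S|\ge L_\beta^{-1}\tn a_p)\ge e^{-L_\beta p}.
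\]
\end{cor}

\begin{rem}
Suppose that the coordinates are independent and symmetric with log-concave tails, normalized as in \cite{AL}. If $u\in B_k(p)$, then fixing one index of $u$ gives slices of norm at most $1$ whose squared norms add up to at most $p$. Together with the description of $Z_p$ in \cite{GK}, this shows that $\|a\|_{\cJ,p}$ is at most a constant times the norm $\|a\|^{\mathcal N}_{\cJ,p}$ of \cite{AL}. Thus Corollary \ref{tails} contains the extension of the upper bound of \cite{AL} to all orders, first proved in \cite[Theorem 1.1]{M}. Under a logarithmic Sobolev inequality we have $Z_p\subset L\sqrt pB_2^n$, so \eqref{upperpoly} also contains the bound for polynomials obtained in that case in \cite{AW}.
\end{rem}

\begin{rem}
Without \eqref{doubling} some change of $p$ in \eqref{upperpoly} is necessary. Let $f(x)=x^2$ on $\R$ and let $X$ be symmetric, with $|X|=b$ with probability $e^{-b}$ and $|X|=1$ otherwise. For $p=b/\ln b$ we have $\|X\|_p\le2$, while $\|X^2\|_p\ge b$.
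\end{rem}

\begin{cor}\label{decoupling}
Let $X$ be centered, $\alpha$-concentrated and $\alpha$-nondegenerate, let $X^1,\ldots,X^d$ be independent copies of $X$, and let $f$ be a polynomial of degree at most $d$. Then for $p\ge2$,
\[
\|f(X)-\E f(X)\|_p\le L\sum_{k=1}^d\big\|\langle\E\nabla^kf(X),X^1\otimes\cdots\otimes X^k\rangle\big\|_{24dp}.
\]
If $X$ satisfies \eqref{doubling} and $Y=X^1+\cdots+X^d$, then $\|f(Y)-\E f(Y)\|_p$ is within a factor $L_\beta$ of $\sum_{k=1}^d\tn{\E\nabla^kf(Y)}_p$.
\end{cor}

The first inequality has no converse for a general $X$, as $f(x)=|x|^2$ on a sphere shows. The second assertion says that adding $d$ independent copies removes this obstruction.

Theorem \ref{upper} is a consequence of the following statement about arbitrary sets. We write $\kappa_k$ for the $k$-th cumulant tensor of a measure or of a random vector, so that $\kappa_1$ is the mean and $\kappa_2$ is the covariance.

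\begin{thm}\label{structure}
Let $X$ be $\alpha$-concentrated, let $q\ge1$, and let $A$ be a Borel set with $\p(X\in A)\ge e^{-q}$. There is a finitely supported probability measure $\nu$ on $A$ such that
\begin{align*}
\kappa_1(\nu)-\kappa_1(X)&\in e^{12q/r}Z_r(X)+LB_2^n&&\text{for all }r\ge2,\\
\kappa_k(\nu)-\kappa_k(X)&\in LB_k(q)&&\text{for }2\le k\le d.
\end{align*}
\end{thm}

\begin{rem}
Two recent preprints, neither of which is used in our proofs, supply more examples. By \cite{O}, a centered log-concave vector with a density and with $\E e^{\langle t,X\rangle^2/b^2}\le2$ for all unit $t$ satisfies the logarithmic Sobolev inequality with constant $Cb^2$. Hence Corollary \ref{tails} applies to all subgaussian isotropic log-concave vectors. By \cite{BKL}, every isotropic log-concave vector satisfies the Poincar\'e inequality with an absolute constant, which implies nondegeneracy (see the appendix). Hence Theorem \ref{lower} applies to all such vectors. We have not proved Theorem \ref{upper} for all log-concave vectors.
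\end{rem}

\section{Proof of Theorem \ref{lower}}\label{lowerproof}

We first replace each vector by a small perturbation of a Gaussian vector. Then we correlate the Gaussian vectors so that their joint moment approximates a prescribed element of $B_k(p)$.

Let $b$ be a square integrable function of independent standard Gaussian vectors $w^1,\ldots,w^k$, $k\le d$, with values in a Euclidean space. If $b=\sum_mb_m$ is its Wiener chaos expansion, put
\[
\|b\|_{(\theta)}^2=\sum_m\theta^{2m}\|b_m\|_2^2 .
\]
Nelson's hypercontractive inequality \cite{N} gives
\begin{equation}\label{nelson}
\|b\|_4\le\|b\|_{(2)}.
\end{equation}
The first lemma is a standard computation with creation and annihilation operators.

\begin{lem}\label{mult}
Let $u$ be a tensor of order $k$ with $\|u\|_\op\le1$. Split its indices into sets $P,Q,J$, where $P$ and $Q$ are nonempty. Contract each index $j\in J$ with $w^j$, and regard the result as a random linear map $V\colon(\R^n)^{\otimes P}\to(\R^n)^{\otimes Q}$. Then
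\[
\|Vb\|_{(\theta)}\le L\|b\|_{(\theta+1)}\qquad\text{for }1\le\theta\le3.
\]
The function $b$ may carry further indices on which $V$ does not act.
\end{lem}

\begin{proof}
Multiplication by $w^j_i$ is the sum of the derivative in $w^j_i$ and its adjoint. Operators with different $j$ commute. Hence $V=\sum_{J'\subset J}V_{J'}$, where $V_{J'}$ acts in three steps. It takes the gradients in $w^j$, $j\in J'$. It applies the flattening of $u$ from $P\cup J'$ to $Q\cup(J\setminus J')$. Finally it applies the adjoints of the gradients in $w^j$, $j\in J\setminus J'$.

On the $m$-th chaos a gradient has norm at most $\sqrt m$ and its adjoint has norm at most $\sqrt{m+1}$. So $V_{J'}$ shifts the order of chaos by a fixed amount, at most $k$, and $\|V_{J'}b_m\|_2\le(m+k)^{k/2}\|b_m\|_2$. The claim follows since $\theta^{m+k}(m+k)^{k/2}\le L(\theta+1)^m$.
\end{proof}

\begin{lem}\label{gaussianpart}
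Let $X$ be centered and $\alpha$-nondegenerate, and let $\delta\in(0,1)$. There are a coupling of $X$ with a standard Gaussian vector $w$ and a symmetric invertible matrix $\Lambda$, with $\|\Lambda\|_\op\le L/\delta$, such that
\[
\E(\Lambda X\,|\,w)=w+R(w),
\]
where $R$ has no chaos components of orders $0$ and $1$, and
\begin{equation}\label{R}
\|\langle t,R\rangle\|_{(4)}\le\delta|t|\ \text{ for all }t,\qquad
\E\nabla R\nabla R^T\le\delta^2\Id,\qquad\E\nabla R^T\nabla R\le\delta^2\Id.
\end{equation}
\end{lem}

\begin{proof}
Let $X_0$ be a copy of $X$, let $W$ be an independent standard Gaussian vector, and put $Y=X_0+\alpha W$ and $m(Y)=\E(X_0|Y)$. Realize $X$ by sampling from the conditional law of $X_0$ given $Y$, conditionally independently of $(X_0,W)$. Then $\E(X|W)=F(W)$, where $F(x)=\E m(X_0+\alpha x)$.

Let $F=\sum_{l\ge1}F_l$ be the chaos expansion. We have $F_1(x)=Bx$ with
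\[
B=\E\, m(Y)W^T=\frac1\alpha\E\, m(Y)(Y-X_0)^T=\frac1\alpha\big(\Cov(X_0)-\Cov(m(Y))\big).
\]
Thus $B=\alpha^{-1}\E\Cov(X_0|Y)$ is symmetric and $B\ge\alpha^{-2}\Id$.

If $g$ is the density of $Y$, then $m(y)=y+\alpha^2\nabla\ln g(y)$. So $m$ is a gradient, and $\partial_i\langle F,e_j\rangle=\partial_j\langle F,e_i\rangle$ in the weak sense. Testing this identity against Hermite polynomials shows that every matrix $\nabla F_l$ is symmetric.

Put $\rho=\delta/(16\alpha^{5/2})$, $w=\rho W+\sqrt{1-\rho^2}G$ and $\Lambda=(\rho B)^{-1}$. Then $\|\Lambda\|_\op\le\alpha^2/\rho$ and $\E(X|w)=\rho Bw+R_0(w)$, where $R_0=\sum_{l\ge2}\rho^lF_l$. Since $\sum_l\|\langle t,F_l\rangle\|_2^2\le\alpha|t|^2$, we get
\[
\|\langle t,R_0\rangle\|_{(4)}\le(4\rho)^2\sqrt\alpha|t|,\qquad
\E\nabla R_0^T\nabla R_0=\E\nabla R_0\nabla R_0^T\le2\rho^4\alpha\Id .
\]
Hence $R=\Lambda R_0$ satisfies \eqref{R}.
\end{proof}

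\begin{prop}\label{block}
Let $2\le k\le d$ and let $X^1,\ldots,X^k$ be as in Theorem \ref{lower}. For every tensor $b$ of order $k$,
\[
\|\langle b,X^1\otimes\cdots\otimes X^k\rangle\|_p\ge\frac1L\sup_{u\in B_k(p)}\langle b,u\rangle.
\]
\end{prop}

\begin{proof}
Apply Lemma \ref{gaussianpart} independently to each $X^j$, with a small $\delta$ to be chosen depending only on $d$. Write $\Phi_j=w^j+R_j(w^j)$. The operator $\bigotimes_j\Lambda_j$ maps $B_k(p)$ into $(L/\delta)^kB_k(p)$. So, by a change of $b$ and Jensen's inequality, it is enough to show that
\begin{equation}\label{blockgoal}
\|\langle b,\Phi_1\otimes\cdots\otimes\Phi_k\rangle\|_p\ge\frac{\delta}{2e^2}\langle b,u\rangle,
\end{equation}
where $u$ maximizes $\langle b,\cdot\rangle$ on $B_k(p)$.

\paragraph{Step 1} We construct a change of measure. Let $V$ be the random $n\times n$ matrix obtained by contracting the indices $3,\ldots,k$ of $u$ with $w^3,\ldots,w^k$. For $k=2$ simply $V=u$. Put
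\[
\phi(V)=V(\Id+\delta^2V^TV)^{-1},
\]
and let $\Theta(V)$ be the nearest point to $\phi(V)$ in the Hilbert--Schmidt ball of radius $\sqrt p/\delta$. The matrix $C=\delta\Theta(V)$ satisfies $\|C\|_\op\le1/2$ and $|C|\le\sqrt p$. We have $\Theta(V)=\phi(V)$ outside the event $\Omega=\{\delta|V|\ge\sqrt p\}$, and $\p(\Omega)\le\delta^2$ because $\E|V|^2=|u|^2\le p$.

Keep the law of $w^3,\ldots,w^k$. Conditionally on these vectors, make $w^1,w^2$ jointly Gaussian, each of them standard, with cross-covariance $C$. The density $h$ of the new law with respect to the old one satisfies
\[
\E h^2=\E\det(\Id-CC^T)^{-1}\le\E e^{2|C|^2}\le e^{2p}.
\]
Therefore $\|h\|_{p/(p-1)}\le\|h\|_2^{2/p}\le e^2$. By H\"older's inequality, the left-hand side of \eqref{blockgoal} is at least $e^{-2}\langle b,M\rangle$, where $M=\E\, h\,\Phi_1\otimes\cdots\otimes\Phi_k$. It remains to prove that
\begin{equation}\label{errorgoal}
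D:=\delta^{-1}M-u\in\tfrac12B_k(p).
\end{equation}

\paragraph{Step 2} We compute $D$. For a deterministic matrix $C$ with $\|C\|_\op\le1/2$, let $\E_C$ be the expectation over such a Gaussian pair, and put $e(C)=\E_CR_1R_2^T$. Then $\E_C\Phi_1\Phi_2^T=C+e(C)$, $e(0)=0$ and $\|e(C)\|_\op\le\delta^2$.

By the Gaussian interpolation formula \cite{P}, the derivative of $e$ in the direction $\dot C$ is $\E_C\nabla R_1\dot C\nabla R_2^T$. By \eqref{R}, its scalar product with a matrix $T$ is
\[
\E_C\langle\nabla R_1^TT,\dot C\nabla R_2^T\rangle\le\delta^2|T||\dot C|.
\]
So $e$ is $\delta^2$-Lipschitz in the Hilbert--Schmidt norm. (One applies the formula to partial sums of the chaos expansions, which also satisfy \eqref{R}, and passes to the limit.)

Each $R_j$ is orthogonal to linear functions, so $\E\, V\otimes\Phi_3\otimes\cdots\otimes\Phi_k=u$. Hence
\[
D=\E\,\Psi(V)\otimes\Phi_3\otimes\cdots\otimes\Phi_k,\qquad
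\Psi(V)=\Theta(V)-V+\delta^{-1}e(\delta\Theta(V)).
\]

\paragraph{Step 3} We record two properties of $\phi$. First,
\begin{equation}\label{phi1}
V-\phi(V)=V\Gamma V,\qquad\Gamma=\delta^2(\Id+\delta^2V^TV)^{-1}V^T,\quad\|\Gamma\|_\op\le\delta.
\end{equation}
Next, let $\mathsf V=\left(\begin{smallmatrix}0&V\\V^T&0\end{smallmatrix}\right)$ and $\mathsf Q=(\Id+i\delta\mathsf V)^{-1}$. The symmetric block matrix built in the same way from $\phi(V)$ is the real part of $\mathsf V\mathsf Q$. The derivative of $\mathsf V\mathsf Q$ in the direction $\dot{\mathsf V}$ equals $\mathsf Q\dot{\mathsf V}\mathsf Q$. Since $\|\mathsf Q\|_\op\le1$ and $\mathsf Q-\Id=-i\delta\mathsf Q\mathsf V$, the map $\phi$ is $1$-Lipschitz in the Hilbert--Schmidt norm and
\[
|\phi'(V)\dot V-\dot V|\le2\delta\big(|V\dot V^T|+|V^T\dot V|\big).
\]
Consequently $\Theta$ is $1$-Lipschitz, $\Psi$ is Lipschitz, and the derivative of $\Psi$ in a direction $\dot V$, wherever it exists, satisfies
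\begin{equation}\label{phi2}
|\Psi'(V)\dot V|\le2\delta\big(|V\dot V^T|+|V^T\dot V|\big)+2\cdot\mathbf 1_\Omega|\dot V|+\delta^2|\dot V|.
\end{equation}

\paragraph{Step 4} We estimate $D$. For a tensor $T$, let $T(\Phi)$ be the result of contracting each of its indices labelled by some $j\ge3$ with $\Phi_j$. The operator which multiplies the $m$-th chaos by $4^m$ factorizes over independent vectors. By \eqref{R} it maps $\Phi_j$ to a centered vector with covariance at most $25\,\Id$. Therefore
\begin{equation}\label{TPhi}
\|T(\Phi)\|_{(4)}\le5^k|T|.
\end{equation}

By duality, \eqref{TPhi} gives $|D|\le L\|\Psi(V)\|_2$. By \eqref{phi1},
\[
|\Psi(V)|\le\delta|V^2|+\mathbf 1_\Omega|V|+\delta^2|V|.
\]
As $\|V\|_{(2)}\le2^k\sqrt p$, Lemma \ref{mult} and \eqref{nelson} yield $|D|\le L\sqrt\delta\sqrt p$.

To bound a flattening of $D$ we estimate $\langle D,T_1\otimes T_2\rangle$, where $T_1,T_2$ are tensors of norm one on complementary nonempty sets of indices. Put $x=T_1(\Phi)$ and $y=T_2(\Phi)$. There are two cases.

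Suppose that $T_1$ carries the index $1$ and $T_2$ the index $2$. Then $x$ and $y$ are vectors. Using \eqref{phi1} and $|\phi(V)y|\le|Vy|$ we get
\[
\langle D,T_1\otimes T_2\rangle=\E\langle x,\Psi(V)y\rangle
\le\E\big(\delta|V^Tx||Vy|+\mathbf 1_\Omega|x||Vy|+\delta|x||y|\big).
\]
By \eqref{TPhi}, \eqref{nelson} and Lemma \ref{mult}, this is at most $L\sqrt\delta$.

Suppose now that $T_1$ carries both $1$ and $2$, and let $j\ge3$ be an index of $T_2$. Then $x$ is a matrix which does not depend on $w^j$, and $y$ is a scalar with mean zero in $w^j$. Let $\mathcal N_j$ be the number operator of $w^j$ and put $v=\nabla_{w^j}\mathcal N_j^{-1}y$. Then $\|v\|_{(4)}\le\|y\|_{(4)}\le L$. Gaussian integration by parts in $w^j$ gives
\[
\langle D,T_1\otimes T_2\rangle=\E\, y\langle x,\Psi(V)\rangle=\E\langle x,\Psi'(V)\dot V\rangle,
\]
where $\dot V$ is defined as $V$, with $v$ in place of $w^j$. Lemma \ref{mult} with $P=\{j\}$ and $Q=\{1,2\}$ gives $\|\dot V\|_{(3)}\le L$. A second application gives $\|V\dot V^T\|_2+\|V^T\dot V\|_2\le L$. By \eqref{phi2} and \eqref{nelson} we again obtain the bound $L\sqrt\delta$.

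Thus $D\in L\sqrt\delta B_k(p)$, with $L$ depending only on $d$. For small $\delta$ this is \eqref{errorgoal}.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{lower}]
Fix $\cJ\in P_d$ and tensors $u_I$ admissible in the definition of $\|a\|_{\cJ,p}$. For every block $I$ and every tensor $b$,
\[
\Big\|\Big\langle b,\bigotimes_{j\in I}X^j\Big\rangle\Big\|_p\ge\frac1L|\langle b,u_I\rangle|.
\]
For $\#I\ge2$ this is Proposition \ref{block}. For a singleton it follows from the definition of $Z_p$ and from $\Cov(X^j)\ge\alpha^{-1}\Id$. Applying it to one block after another, conditionally on the remaining vectors, we get $\|S\|_p\ge L^{-1}|\langle a,\bigotimes_Iu_I\rangle|$.
\end{proof}

\section{Preliminary facts}\label{prelim}

\subsection{The Poincar\'e inequality}

A vector $X$ has Poincar\'e constant at most $\beta$ if $\Var g(X)\le\beta\E|\nabla g(X)|^2$ for all smooth compactly supported $g$. Then $X$ has all moments, and the inequality extends to smooth $g$ with $g(X),\nabla g(X)\in L_2$. Poincar\'e constants are subadditive for sums of independent vectors, and that of $s\cE$ is $4s^2$.

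If $\mu$ satisfies $\mathrm T(\alpha)$, its Poincar\'e constant is at most $\alpha$ (cf.\ \cite{BGL,GL}). Indeed, the dual form of $\mathrm T(\alpha)$ is $\int e^{Qg}d\mu\le\exp\int g\,d\mu$, where $Qg(x)=\inf_y\{g(y)+c(x-y)/\alpha\}$. For smooth compactly supported $g$ we have $Q(\varepsilon g)=\varepsilon g-\alpha\varepsilon^2|\nabla g|^2/2+o(\varepsilon^2)$ uniformly, and it suffices to compare the terms of order $\varepsilon^2$.

\subsection{Appell tensors and cumulants}

The Appell tensors $A^X_k(x)$ and the cumulants $\kappa_k(X)$ are the symmetric tensors given by the formal power series
\[
\frac{e^{\langle z,x\rangle}}{\E e^{\langle z,X\rangle}}=\sum_{k\ge0}\frac{\langle A^X_k(x),z^{\otimes k}\rangle}{k!},\qquad
\ln\E e^{\langle z,X\rangle}=\sum_{k\ge1}\frac{\langle\kappa_k(X),z^{\otimes k}\rangle}{k!}.
\]
They involve only moments of order at most $k$. Their relation to the Poincar\'e inequality is also central in \cite{BKL}. For a set $I$ we write $A_I$ and $\kappa_I$ for the tensors of order $\#I$ with indices labelled by $I$.

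The following identities are obtained by comparing coefficients. For $k\ge1$ we have $\E A^X_k(X)=0$, and for symmetric $T$ the gradient of $\langle T,A_k^X\rangle$ is $k$ times the contraction of $T$ with $A^X_{k-1}$. If $N$ is independent of $X$, $Y$ is another random vector and $f$ is a polynomial of degree at most $d$, then
\begin{align}
\E\big(A_k^{X+N}(X+N)\,\big|\,X\big)&=A^X_k(X),\label{A1}\\
f(x)&=\sum_{k=0}^d\frac1{k!}\langle\E\nabla^kf(X),A^X_k(x)\rangle,\label{A2}\\
\E A^X_k(Y)&=\sum_{\cJ\in P_k}\bigotimes_{I\in\cJ}\big(\kappa_I(Y)-\kappa_I(X)\big).\label{A3}
\end{align}
For a nonempty proper subset $J$ of $\{1,\ldots,k\}$,
\begin{equation}\label{A4}
\E\, A^X_J(X)\otimes A^X_{J^c}(X)=\sum_{\cJ}\bigotimes_{I\in\cJ}\kappa_I(X),
\end{equation}
where the sum is over the partitions all of whose blocks meet both $J$ and $J^c$. In particular,
\begin{equation}\label{A5}
\kappa_k(X)=\E\,(X-\E X)\otimes A^X_{k-1}(X)\qquad\text{for }k\ge2.
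\end{equation}

We call $X$, or its law, \emph{$K$-regular} if $\E|X|^{4d}<\infty$ and
\[
\|\langle T,A^X_k(X)\rangle\|_4\le K|T|\qquad\text{for all }1\le k\le d\text{ and all tensors }T.
\]
Coordinate projections of a $K$-regular vector are $K$-regular. In a fixed dimension, the best constant $K$ is a continuous function of the moments of order at most $4d$.

\begin{lem}\label{regular}
If $N$ is independent of $X$ and $X+N$ has Poincar\'e constant at most $\beta$, then $X$ is $K$-regular, with $K$ depending only on $d$ and $\beta$.
\end{lem}

\begin{proof}
By \eqref{A1} we may assume $N=0$. Let $F$ be a polynomial with values in a Euclidean space and $\E F(X)=0$. The Poincar\'e inequality, applied to $|F|^2$ and to the coordinates of $F$, gives
\[
\|F\|_4^4\le4\beta\|F\|_4^2\|\nabla F\|_4^2+\beta^2\|\nabla F\|_4^4,
\]
so $\|F\|_4^2\le5\beta\|\nabla F\|_4^2$. The derivatives of $\langle T,A_k^X\rangle$ of orders $0,\ldots,k-1$ have mean zero, and the $k$-th one has norm at most $k!|T|$. Iterating, we get the bound $(5\beta)^{k/2}k!|T|$.
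\end{proof}

\begin{lem}\label{bessel}
Let $X$ be $K$-regular and let $V$ be a square integrable random vector of any dimension, defined on the same probability space.
\begin{itemize}
\item[{\rm(i)}] $\|\kappa_k(X)\|_\op\le L_K$ for $2\le k\le d$.
\item[{\rm(ii)}] $|\E\, V\otimes A^X_k(X)|^2\le K^2\E|V|^2$ for $1\le k\le d$.
\item[{\rm(iii)}] If $\|V_i\|_2\le b$ for all $i$, then $|\E\, V\otimes A^X_k(X)|^2\le6K^2(1+b)\E c(V)$ for $1\le k\le d$.
\end{itemize}
\end{lem}

\begin{proof}
Flatten \eqref{A4} along $J,J^c$. The left-hand side has operator norm at most $K^2$. One term on the right is $\kappa_k(X)$, and the others are tensor products of flattenings of cumulants of lower order. This gives (i) by induction.

By H\"older's inequality, $|\E V_iA^X_k(X)|\le K\|V_i\|_{4/3}$. Summing the squares proves (ii). For (iii), split $V_i$ according to whether $|V_i|\le1$, and use $\|\xi\|_{4/3}^2\le\|\xi\|_1\|\xi\|_2$ for the large part. We get
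\[
\|V_i\|_{4/3}^2\le2\E V_i^2\mathbf 1_{\{|V_i|\le1\}}+2b\,\E|V_i|\mathbf 1_{\{|V_i|>1\}},
\]
and (iii) follows from \eqref{cost}.
\end{proof}

\subsection{Entropy estimates}

Let $U$ be a random variable with finitely many values. Its mutual information with $Z$ is $\MI(U;Z)=\E H(\cL(Z|U)|\cL(Z))$. We will use the data processing inequality, the joint convexity of $H$, and the identity
\begin{equation}\label{chain}
\E H(\cL(Z|U)\,|\,\mu)=\MI(U;Z)+H(\cL(Z)|\mu).
\end{equation}
The next lemma is a version of the familiar fact that smoothing turns transport bounds into entropy bounds (cf.\ \cite{BGL}).

\begin{lem}\label{smoothing}
Let $U,Z,Z'$ be defined on one probability space, with $Z'$ independent of $U$. Then for $s\ge1$,
\[
\MI(U;Z+s\cE)\le\frac3s\E c(Z-Z').
\]
\end{lem}

\begin{proof}
For points $z,z'$ and $v=(z-z')/s$,
\[
H(\cL(z+s\cE)|\cL(z'+s\cE))=\sum_i\big(e^{-|v_i|}+|v_i|-1\big)\le\sum_i\min(|v_i|,v_i^2)\le\frac3sc(z-z').
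\]
Now use \eqref{chain} with $\mu=\cL(Z'+s\cE)=\cL(Z'+s\cE\,|\,U)$, and the joint convexity of $H$.
\end{proof}

\section{The decomposition lemma}\label{decompsection}

The following lemma splits any finitely supported measure into pieces which satisfy a Poincar\'e inequality after smoothing. At least half of the information used by the splitting is still visible after smoothing. The link between the convex envelope and maximal correlation in the proof is taken from \cite{AGKN}.

\begin{lem}\label{decomposition}
Let $Z$ be a random vector with finitely many values, and let $M$ be an independent vector with Poincar\'e constant at most $\beta$. There is a random variable $U$ with finitely many values, with $(U,Z)$ independent of $M$, such that
\begin{itemize}
\item[{\rm(i)}] $\MI(U;Z)\le2\,\MI(U;Z+M)$;
\item[{\rm(ii)}] for each value $u$, the law $\cL(Z+M\,|\,U=u)$ has Poincar\'e constant at most $2\beta$.
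\end{itemize}
\end{lem}

\begin{proof}
Let $\pi_0=\cL(Z)$ and write $\hat\pi=\pi*\cL(M)$. On the simplex of probability measures $\pi$ on the support of $\pi_0$, consider
\[
F(\pi)=\tfrac12H(\pi|\pi_0)-H(\hat\pi|\hat\pi_0).
\]
The density $d\hat\pi/d\hat\pi_0$ is linear in $\pi$ and uniformly bounded, so $F$ is continuous. The convex hull of its graph is therefore compact. Hence, among all finite convex combinations $\pi_0=\sum_u\lambda_u\pi_u$, there is one which minimizes $\sum_u\lambda_uF(\pi_u)$.

Choose $U$ so that $\p(U=u)=\lambda_u>0$ and $\cL(Z|U=u)=\pi_u$. Then
\[
\tfrac12\MI(U;Z)-\MI(U;Z+M)=\sum_u\lambda_uF(\pi_u)\le F(\pi_0)=0,
\]
which is (i).

Fix $u$ and work conditionally on $U=u$. Let $\E g(Z)=0$ and put $\hat g=\E(g(Z)|Z+M)$. For small $\varepsilon$ we may split $\pi_u$ further into two halves $\pi_\pm=(1\pm\varepsilon g)\pi_u$. By minimality and \eqref{chain},
\begin{align*}
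0\le F(\pi_+)+F(\pi_-)-2F(\pi_u)&=\sum_\pm\Big(\tfrac12H(\pi_\pm|\pi_u)-H(\hat\pi_\pm|\hat\pi_u)\Big)\\
&=\varepsilon^2\Big(\tfrac12\E g(Z)^2-\E\hat g^2\Big)+o(\varepsilon^2).
\end{align*}
So conditional expectation, as a map from centered functions of $Z$ to centered functions of $Z+M$, has norm at most $1/\sqrt2$. The same is true of its adjoint. For a test function $\psi=\psi(Z+M)$ we thus have
\[
\Var\psi=\E\Var(\psi|Z)+\Var\E(\psi|Z)\le\beta\E|\nabla\psi|^2+\tfrac12\Var\psi,
\]
which is (ii).
\end{proof}

\section{Stability of cumulants}\label{stabsection}

\begin{prop}\label{stability}
Let $\mu$ satisfy $\mathrm T(\alpha)$ and let $\rho$ be a $K$-regular probability measure. Then for $2\le k\le d$,
\[
|\kappa_k(\rho)-\kappa_k(\mu)|^2\le L_K\cT(\rho,\mu).
\]
\end{prop}

If an optimal coupling of $\mu$ and $\rho$ were itself regular, this would follow quickly from \eqref{A5}. We split the coupling into regular pieces and show that the splitting changes the cumulants only by a controlled amount.

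\begin{proof}
We use induction on $k$, for all $K$ at once. The case $k=2$ is covered by the same argument and needs no hypothesis. By Lemma \ref{regular} we may enlarge $K$ so that $\mu$ is $K$-regular too.

Fix $\tau>\cT(\rho,\mu)$, and take $X_0\sim\mu$ and $Y_0\sim\rho$ with $\E c(Y_0-X_0)<\tau$. Approximate $(X_0,Y_0)$ in $L_{4d}$ by a function $Z=(X,Y)$ of this pair with finitely many values. If the approximation is good enough, then $X$ and $Y$ are $2K$-regular and
\[
\E c(X-X_0)\le\tau,\qquad\E c(Y-X)\le\tau.
\]
Cumulants converge along such approximations, so it suffices to prove that
\begin{equation}\label{stabgoal}
|\kappa_k(Y)-\kappa_k(X)|^2\le L_K\tau.
\end{equation}

\paragraph{Step 1} We split the coupling. Apply Lemma \ref{decomposition} to $Z$ and to $M=s\cE$ in $\R^{2n}$, with $s=96\alpha$. Take $U$ conditionally independent of $(X_0,Y_0)$ given $Z$, and put $m=\MI(U;Z)<\infty$. By Lemma \ref{regular}, all the laws $\cL(Z|U=u)$ are $K_0$-regular, with $K_0$ depending only on $d$ and $\alpha$.

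For each $u$, couple $\cL(X_0|U=u)$ optimally with $\mu$. This produces a vector $X'\sim\mu$, independent of $U$, such that
\[
\E c(X_0-X')\le\alpha\MI(U;X_0)\le\alpha m.
\]
By \eqref{cost}, $\E c(X-X')+\E c(Y-X')\le8(\tau+\alpha m)$. Lemma \ref{decomposition}(i) and Lemma \ref{smoothing}, with $Z'=(X',X')$, now give
\[
m\le\frac{48}s(\tau+\alpha m)=\frac\tau{2\alpha}+\frac m2 .
\]
Hence $\alpha m\le\tau$ and
\begin{equation}\label{close}
\E c(X-X')+\E c(Y-X')\le16\tau.
\end{equation}

\paragraph{Step 2} We compare $X$ and $Y$ inside each piece. Write $\kappa_j(Y|U)$ for the cumulants of $\cL(Y|U)$. Cumulants are multilinear, so $\kappa_k(Y|U)-\kappa_k(X|U)$ is a sum of $k$ conditional joint cumulants. In each of them one argument is $Y-X$ and the others are $X$ or $Y$.

By \eqref{A5}, each of these is, up to the order of indices, a coordinate projection of $\E(V\otimes A_{k-1}(Z)|U)$. Here $V=Y-X-\E(Y-X|U)$, and $A_{k-1}$ is the Appell tensor of $\cL(Z|U)$. The coordinates of $V$ have conditional $L_2$ norms at most $2K_0$. By \eqref{cost} and Jensen's inequality, $\E c(V)\le4\tau$. Applying Lemma \ref{bessel}(iii) conditionally on $U$, we get
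\begin{equation}\label{inside}
\E|\kappa_k(Y|U)-\kappa_k(X|U)|^2\le L\tau.
\end{equation}

\paragraph{Step 3} We compare $Y$ with its pieces. Put $\Delta_j=\kappa_j(Y|U)-\kappa_j(Y)$. Apply \eqref{A3} to $\cL(Y|U)$ and group the partitions according to the block which contains $1$. This gives
\[
\E(A^Y_k(Y)|U)=\sum_{I\ni1}\Delta_I\otimes\E(A^Y_{I^c}(Y)|U).
\]
The left-hand side has mean zero, so
\begin{equation}\label{total}
\E\Delta_k=-\sum_{1\in I\subsetneq\{1,\ldots,k\}}\E\,\Delta_I\otimes A^Y_{I^c}(Y).
\end{equation}
We claim that each term on the right has squared norm at most $L_K\tau$.

Consider first $I=\{1\}$. The coordinates of $\Delta_1=\E(Y|U)-\E Y$ have $L_2$ norms at most $2K$. Since $X'$ is independent of $U$, we also have $\Delta_1=\E(Y-X'|U)-\E(Y-X')$, so $\E c(\Delta_1)\le64\tau$ by \eqref{close}. The claim follows from Lemma \ref{bessel}(iii).

Now let $2\le j=\#I<k$. We compare both $\kappa_j(Y|U)$ and $\kappa_j(Y)$ with $\kappa_j(\mu)$ by the induction hypothesis. Since $\cL(X'|U)=\mu$, \eqref{close} gives
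\[
\E|\Delta_j|^2\le L_K\Big(\E\,\cT(\cL(Y|U),\mu)+\cT(\cL(Y),\mu)\Big)\le L_K\E c(Y-X')\le L_K\tau.
\]
The claim follows from Lemma \ref{bessel}(ii).

By \eqref{total}, $|\E\kappa_k(Y|U)-\kappa_k(Y)|^2\le L_K\tau$. The same argument applies to $X$. Together with \eqref{inside} this proves \eqref{stabgoal}.
\end{proof}

\section{Proof of Theorem \ref{structure}}\label{structproof}

Let $\mu=\cL(X)$ and let $N$ be such that $\mu'=\cL(X+N)$ satisfies $\mathrm T(\alpha)$. Both $X$ and $N$ have all moments, because their sum does. Let $Y_0$ have the law $\mu(\,\cdot\,|A)$, so that $H(\cL(Y_0)|\mu)\le q$. Choose a function $Y$ of $Y_0$ with finitely many values, all of them in $A$, such that $\E|Y-Y_0|^2\le1/4$.

Let $X''$ be a copy of $X$, and take $Y_0,N,X'',\cE$ independent. Put $s=24\alpha$ and
\[
M=N+X''+s\cE.
\]
Since $N+X''\sim\mu'$, the Poincar\'e constant of $M$ is at most $\alpha+4s^2$. Apply Lemma \ref{decomposition} to $Y$ and $M$. Take $U$ conditionally independent of $Y_0$ given $Y$, with $(U,Y_0)$ independent of $(N,X'',\cE)$. Set
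\[
m=\MI(U;Y),\qquad h_u=H(\cL(Y_0|U=u)|\mu),\qquad\varepsilon_u=\E(|Y-Y_0|^2\,|\,U=u).
\]
Then $\E\varepsilon_U\le1/4$, and $\E h_U\le m+q$ by \eqref{chain}. Adding $N$ does not increase relative entropy, so $\mathrm T(\alpha)$ and \eqref{cost} give
\begin{equation}\label{piececost}
\cT(\cL(Y+N|U=u),\mu')\le2\alpha h_u+\varepsilon_u.
\end{equation}
Optimal couplings in \eqref{piececost} define a vector $Z'\sim\mu'$ independent of $U$. By Lemma \ref{decomposition}(i), data processing and Lemma \ref{smoothing},
\[
m\le2\,\MI(U;Y+N+s\cE)\le\frac6s\Big(2\alpha(m+q)+\frac14\Big)\le\frac{m+q}2+\frac14.
\]
Hence $m\le q+1/2$ and $\E h_U\le5q/2$. By Markov's inequality there is a value $u$ with
\[
h_u\le5q,\qquad\varepsilon_u\le1.
\]
We take $\nu=\cL(Y|U=u)$. This is a finitely supported measure on $A$.

By Lemmas \ref{decomposition}(ii) and \ref{regular}, the measures $\nu$, $\nu'=\nu*\cL(N)$ and $\mu$ are $L$-regular. Let $2\le k\le d$. Lemma \ref{bessel}(i) gives $\|\kappa_k(\nu)-\kappa_k(\mu)\|_\op\le L$. Cumulants add under convolution, so Proposition \ref{stability} and \eqref{piececost} give
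\[
|\kappa_k(\nu)-\kappa_k(\mu)|^2=|\kappa_k(\nu')-\kappa_k(\mu')|^2\le Lq.
\]
Thus $\kappa_k(\nu)-\kappa_k(\mu)\in LB_k(q)$.

It remains to locate $z=\kappa_1(\nu)$. Fix $t\in\R^n$. Regularity of $\nu$ and the bound $\varepsilon_u\le1$ give $\E(\langle t,Y_0-z\rangle^2|U=u)\le L|t|^2$. So, for a suitable $L$, the half-space $B=\{x\colon\langle t,x-z\rangle\ge-L|t|\}$ satisfies $\p(Y_0\in B|U=u)\ge1/2$. By data processing,
\[
5q\ge h_u\ge\frac12\ln\frac1{\mu(B)}-\ln2,
\]
whence $\mu(B)\ge e^{-12q}$. Chebyshev's inequality now yields, for every $r\ge2$,
\[
\langle t,z-\E X\rangle\le e^{12q/r}\|\langle t,X-\E X\rangle\|_r+L|t|.
\]
The right-hand side is the support function of $e^{12q/r}Z_r(X)+LB_2^n$, which completes the proof.\qed

\section{Proof of Theorem \ref{upper} and of the corollaries}\label{upperproof}

\begin{proof}[Proof of Theorem \ref{upper}]
We may assume that $\E f(X)=0$. Put $r=24dp$ and $R=\sum_{k=1}^d\tn{\E\nabla^kf(X)}_r$.

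Let $q\ge1$ and suppose that $\p(f(X)>t)\ge e^{-q}$. Let $\nu$ be the measure given by Theorem \ref{structure} for $A=\{f>t\}$. By \eqref{A2} and \eqref{A3},
\[
t<\int f\,d\nu=\sum_{k=1}^d\frac1{k!}\sum_{\cJ\in P_k}\Big\langle\E\nabla^kf(X),\bigotimes_{I\in\cJ}\big(\kappa_I(\nu)-\kappa_I(X)\big)\Big\rangle .
\]
We have $B_k(q)\subset\max(1,\sqrt{q/r})B_k(r)\subset e^{12q/r}B_k(r)$. So each factor lies in $Le^{12q/r}$ times the set prescribed for its block in the definition of $\|\cdot\|_{\cJ,r}$. There are at most $d$ factors, and therefore $t<Le^{12dq/r}R=Le^{q/(2p)}R$.

Applying this also to $-f$, we obtain
\[
\p\big(|f(X)|^p>(LR)^pe^{q/2}\big)\le2e^{-q}\qquad\text{for all }q\ge1.
\]
Integration gives \eqref{upperpoly}.

For \eqref{upperchaos}, note that $X=(X^1,\ldots,X^d)$ is $\alpha$-concentrated in $\R^{dn}$, because $\mathrm T(\alpha)$ tensorizes. Let $f(x^1,\ldots,x^d)=\langle a,x^1\otimes\cdots\otimes x^d\rangle$. Then $\E\nabla^kf(X)=0$ for $k<d$, and $\nabla^df$ is a sum of $d!$ permuted copies of $a$. The projection onto the $j$-th copy of $\R^n$ is a contraction and maps $Z_r(X)$ into $Z_r(X^j)$. Hence $\tn{\nabla^df}_r\le d!\,\tn a_r$.
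\end{proof}

\begin{proof}[Proof of Corollary \ref{tails}]
We have $B_k(2p)\subset\sqrt2B_k(p)$ and $Z_{2p}(X^j)\subset\beta Z_p(X^j)$, so $\tn a_{2p}\le L_\beta\tn a_p$. The moment estimate follows from Theorems \ref{lower} and \ref{upper}, and it implies $\|S\|_{2p}\le L_\beta\|S\|_p$. The two tail bounds follow from the Markov and Paley--Zygmund inequalities applied to $|S|^p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{decoupling}]
The first inequality is \eqref{upperpoly} followed by Theorem \ref{lower}.

The vector $Y$ is $d\alpha$-concentrated, by tensorization and the inequality $c(\sum_{j\le d}x^j)\le d\sum_{j\le d}c(x^j)$. Also $Z_p(X)\subset Z_p(Y)\subset dZ_p(X)$, so it does not matter which of the two vectors is used to define $\tn\cdot_p$. Put $T_k=\E\nabla^kf(Y)$ and $g_k=\langle T_k,A^Y_k(Y)\rangle/k!$. Then $f(Y)-\E f(Y)=\sum_{k=1}^dg_k$, and $\|g_k\|_p\le L_\beta\tn{T_k}_p$ by Theorem \ref{upper} and \eqref{doubling}. This is the upper bound.

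Let $\E_j$ denote integration with respect to $X^j$. The operator
\[
(\Id-\E_1)\cdots(\Id-\E_k)\E_{k+1}\cdots\E_d
\]
has norm at most $2^k$ on $L_p$, and it maps $g_1+\cdots+g_k$ to $\langle T_k,X^1\otimes\cdots\otimes X^k\rangle$. By Theorem \ref{lower},
\[
\tn{T_k}_p\le L\|f(Y)-\E f(Y)\|_p+L_\beta\sum_{l>k}\tn{T_l}_p .
\]
Downward induction on $k$ gives the lower bound.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Proposition \ref{examples}]
(a) We may assume that $\E X=0$. The density of $X_i+\beta\cE_i$ is $(2\beta)^{-1}\E e^{-|y-X_i|/\beta}$, which is within a factor $2$ of the density of $\beta\cE_i$. So its Poincar\'e constant is at most $16\beta^2$. By \cite{BGL}, an absolutely continuous measure on $\R$ with a finite Poincar\'e constant satisfies $\mathrm T(\alpha)$, with $\alpha$ depending only on that constant. Tensorization shows that $X$ is concentrated.

We turn to nondegeneracy. Clearly $\Var X_i\le2\beta^2$. Let $\xi$ be the difference of two independent copies of $X_i$, let $\gamma$ be the density of $\alpha G_i$, and let $g\le\gamma(0)$ be the density of $X_i+\alpha G_i$. With $X_i'$ an independent copy of $X_i$,
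\begin{align*}
\E\Var(X_i\,|\,X_i+\alpha G_i)&=\frac12\E\,(X_i-X_i')^2\int\frac{\gamma(y-X_i)\gamma(y-X_i')}{g(y)}\,dy\\
&\ge\frac1{2\sqrt2}\E\,\xi^2e^{-\xi^2/(4\alpha^2)}\ge\frac1{2\sqrt2}\Big(\frac2\beta-\frac{\E\xi^4}{4\alpha^2}\Big).
\end{align*}
Since $\E\xi^4$ is bounded in terms of $\beta$, this exceeds $1/\alpha$ for large $\alpha$. By independence, the conditional covariance matrix is diagonal.

(b) The logarithmic Sobolev inequality implies $W_2^2(\nu,\mu)\le\beta H(\nu|\mu)$ for the quadratic Wasserstein distance (\cite{OV}, see also \cite{GL}), and hence $\mathrm T(\beta)$. So $X$ is $\beta$-concentrated.

For nondegeneracy we use only that $Z=X+\sigma G$ has Poincar\'e constant at most $\beta$. This gives $\Cov(X)\le\beta\Id$. Let $Y=Z+sG'$, where $G'$ is an independent standard Gaussian vector. Put $\xi=\langle t,X\rangle$, $g(Y)=\E(\xi|Y)$ and $\psi(z)=\E g(z+sG')$. We have $\nabla\psi(z)=s^{-1}\E g(z+sG')G'$. By the Poincar\'e and Bessel inequalities, $\Var\psi(Z)\le\beta s^{-2}\Var g(Y)$. Therefore
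\[
\Var g(Y)=\Cov(\xi,\psi(Z))\le\big(\beta s^{-2}\Var\xi\,\Var g(Y)\big)^{1/2}.
\]
For $s^2\ge2\beta$ this means $\Var g(Y)\le\frac12\Var\xi$, that is, $\E\Cov(X|Y)\ge\frac12\Cov(X)$. So $X$ is $2\beta$-nondegenerate.

(c) Let $Y=X+\sigma G$ with $\sigma^2=2\beta$, and let $g$ be the density of $Y$. Since $|X|$ is constant, the law of $X$ given $Y=y$ has density proportional to $e^{\langle y,x\rangle/\sigma^2}$ with respect to $\cL(X)$. As in \cite{BB},
\[
-\nabla^2\ln g(y)=\sigma^{-2}\Id-\sigma^{-4}\Cov(X|Y=y)\ge\frac1{4\beta}\Id .
\]
By the Bakry--\'Emery criterion \cite{BE}, $Y$ satisfies the logarithmic Sobolev inequality with constant $8\beta$, and (b) applies.
\end{proof}

\end{document}
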